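\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}
\newcommand{\CR}{\mathcal{R}}\newcommand{\CM}{\mathcal{M}}\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CJ}{\mathcal{J}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fk}{\mathfrak{k}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fX}{\mathfrak{X}}\newcommand{\fC}{\mathfrak{C}}
\newcommand{\tH}{\widetilde{H}}\newcommand{\tF}{\widetilde{F}}
\newcommand{\la}{\mathrm{la}}\newcommand{\Xt}{X_{\mathrm{tri}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\HT}{HT}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\As}{As}
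\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\unr}{unr}\DeclareMathOperator{\Frob}{Frob}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Potential automorphy beyond regular weights and CM fields]{Potential automorphy with repeated Hodge--Tate numbers, and over quadratic extensions of totally real fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Patrikis and Taylor proved that a pure, regular, odd, essentially self-dual compatible system over a totally real field is potentially automorphic. We extend their theorem to every quadratic extension of a totally real field which has a real place, and to many systems whose Hodge--Tate numbers occur twice. We assume neither irreducibility, nor large image, nor ordinarity. We deduce the Sato--Tate conjecture for elliptic curves over any quadratic extension of a totally real field, and the meromorphic continuation of the zeta function of any Picard curve over a totally real field.
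\end{abstract}
\maketitle

\section*{Introduction.}

This paper takes up the main theorem of Patrikis and Taylor \cite{PT}.

Let $K$ and $M$ be number fields. A rank $n$ {\em weakly compatible system} $\CR$ of representations of $G_K$ consists of a semi-simple $r_\lambda:G_K\to\GL_n(\overline M_\lambda)$ for each prime $\lambda$ of $M$. Outside a finite set $S$ of places these share their Frobenius polynomials $Q_v\in M[X]$. They are de Rham, and crystalline outside $S$, and their multiset $H_\tau$ of $\tau$-Hodge--Tate numbers does not depend on $\lambda$. One calls $\CR$ {\em regular} if no $H_\tau$ has a repeated element. Following \cite{FP}, we call it {\em weakly regular} if no integer occurs more than twice in any $H_\tau$.

Our main result is the following. (See theorems \ref{cm} and \ref{quad}.)

\begin{ithm}\label{A} Let $F$ be a totally real field and let $K/F$ be an extension of degree at most two with at least one real place. Let $\CR$ be a rank $n$ weakly compatible system of representations of $G_K$ with the following properties.
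\begin{enumerate}
\item {\bf (Purity)} For some $w$ and all $v\notin S$ the roots of $Q_v$ are Weil numbers of weight $w$.
\item {\bf (Hodge--Tate numbers)} Either
\begin{enumerate}
\item $\CR$ is regular; or
\item $K=F$, the system $\CR$ is weakly regular, and at least one $H_\tau$ has at least $n-2$ distinct elements.
\end{enumerate}
\item {\bf (Odd essential self-duality)} The $r_\lambda$ are all symplectic (resp.\ all orthogonal), and their multipliers are the restrictions of a weakly compatible system of totally odd (resp.\ totally even) characters of $G_F$.
\end{enumerate}
Then $\CR$ becomes automorphic over $KF'$ for some finite, Galois, totally real extension $F'/F$. For each $\imath:M\hookrightarrow\C$ the function $L^S(\imath\CR,z)$ is, up to finitely many Euler factors, a product of integral powers of cuspidal automorphic $L$-functions. In particular it continues meromorphically to $\C$.
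\end{ithm}

The theorem of \cite{PT} is the case $K=F$ of (2a). Beyond that case the closest earlier work is that of Boxer, Calegari, Gee and Pilloni \cite{BCGP1}. It treats ordinary symplectic representations with Hodge--Tate numbers $0,0,1,1$, and hence abelian surfaces over $F$ and elliptic curves over $K$.

There is also a statement for all weakly regular polarized systems. (See theorem \ref{cm}.)

\begin{ithm}\label{B} Let $F$ be a CM or totally real field with normal closure $\tF$, and let $(\CR,\{\mu_\lambda\})$ be a pure, weakly regular, totally odd, polarized weakly compatible system of representations of $G_F$. For $\lambda$ above a set of primes of positive density we have
\[ r_\lambda|_{G_{\tF}}\cong r'\oplus h\oplus \mu_\lambda(h^c)^\vee , \]
where $r'$ is potentially automorphic, $h$ is regular, and $h$ and $\mu_\lambda(h^c)^\vee$ have the same Hodge--Tate numbers.

Suppose that some $H_\tau$ has at most one repeated element, or that $r_\lambda|_{G_{\tF}}$ is irreducible for $\lambda$ above a set of primes of positive density. Then $\CR$ is potentially automorphic and its $L$-functions are as in theorem \ref{A}.
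\end{ithm}

Here are two consequences. (See corollaries \ref{st} and \ref{pic}.)

\begin{icor} The Sato--Tate conjecture holds for every elliptic curve without complex multiplication over a quadratic extension of a totally real field, for instance over $\Q(\sqrt[4]{2})$.\end{icor}

\begin{icor} The zeta function of a smooth Picard curve $y^3=f(x)$, $\deg f=4$, over a totally real field continues meromorphically to $\C$.\end{icor}

The first was proved over CM fields in \cite{ACC}. For the $p$-adic modularity of some Picard curves over $\Q$ see \cite{BK}.

One would like to drop the last condition in (2b). The resulting statement would apply to $\mathcal S\oplus\mathcal S^\vee(-w)$ for every pure regular system $\mathcal S$, self-dual or not. Theorem \ref{B} shows that such regular summands are the only obstruction. We do not treat them. Nor do we prove strict compatibility, so the functional equations we obtain have unidentified factors at finitely many places.

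As in \cite{PT}, we use purity to polarize the irreducible constituents of $r_\lambda$. Over $K$ we then induce to $F$. The representations which arise are irregular and are often induced, so what has to be shown is that

\medskip
\noindent{\em automorphy lifting holds for weakly regular, potentially diagonalizable representations, with no condition on their algebraic monodromy group.}
\medskip

\noindent This is theorem \ref{lift}. Using the patched eigenvariety of Breuil, Hellmann and Schraen we find our representation in the completed cohomology of $U(m,m)$, and it remains to see that it is classical. The principle that classicality in irregular weight is governed by the Sen operator is due to Pan \cite{Pan} for $\GL_2$. It was extended to ordinary forms on $\mathrm{GSp}_4$ in \cite{BCGP2}; see also \cite{Ji} for Hilbert modular forms. We add two things. The first is a criterion for classicality in terms of a matrix factorization (theorem \ref{crit}), deduced from the theorems of Rodr\'iguez Camargo \cite{RC} and of Soergel. The second is a determination of the Galois action on completed cohomology which uses inertia at Taylor--Wiles primes in place of large monodromy (lemma \ref{typic}).

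We use the terminology of sections 1.3, 1.4, 2.1 and 5.1 of \cite{BLGGT}. Thus CM fields may be totally real, and $\epsilon$ is the cyclotomic character, with Hodge--Tate number $-1$. {\em Sen weights} are the negatives of Hodge--Tate numbers. We depart from \cite{BLGGT} in calling $s$ {\em automorphic} if, for each $\imath:\overline\Q_l\cong\C$, the Frobenius eigenvalues of $\imath s$ at almost all places are the Satake parameters of an isobaric automorphic representation. We use the classification of \cite{Mok}, which is unconditional by \cite{AGI} and \cite{HD}.

\section{Generalities on pure compatible systems.}

In this section $\CR$ is a weakly compatible system, pure of weight $w$, over an arbitrary number field $K$. A multiple of $\CR$ is realized over the fields $M_\lambda$, and restriction of scalars gives a system with rational coefficients. Section 5.2 of \cite{BLGGT}, which rests on work of Serre and Larsen and does not assume regularity, then provides a finite Galois extension $K^0/K$ with two properties.
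\begin{itemize}
\item The Zariski closure of $r_\lambda(G_{K^0})$ is connected for all $\lambda$.
\item For $\lambda$ above a set of primes of density one, the irreducible constituents of $r_\lambda|_{G_{K^0}}$ have irreducible reductions, and non-isomorphic constituents have non-isomorphic reductions. (Proposition 5.2.2 of \cite{BLGGT}.)
\end{itemize}

We call a mod $l$ representation $\bar s$ of $G_K$ {\em generic} if there is a prime $q\ne l$, split completely in $K$, such that for all $v|q$ the representation $\bar s$ is unramified at $v$ and $q$ is not an eigenvalue of $\operatorname{ad}\bar s(\Frob_v)$. By the Cebotarev density theorem there are then infinitely many such $q$. If $K/\Q$ is Galois, genericity persists over any $K'$ which is Galois over $\Q$ and linearly disjoint over $K$ from the normal closure of $\overline K^{\ker\bar s}(\zeta_l)$.

\begin{lem}\label{res} For $l$ in a set of density one, $\lambda|l$, and $s$ an irreducible constituent of $r_\lambda$, the representation $s$ is potentially diagonalizable above $l$, the representation $\bar s$ is generic, and $\bar s|_{G_{K(\zeta_l)}}$ is irreducible.\end{lem}

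\begin{proof} For large $l$ the first assertion is lemma 1.4.3 of \cite{BLGGT}. Fix a prime $q$ which splits completely in $K$ and lies below no place of $S$. By purity $q$ is not a ratio of two roots of any $Q_v$ with $v|q$. This remains true modulo almost all $\lambda$, which gives the second assertion.

Take $l\nmid[K^0:K]$ in the density one set above, and choose a stable lattice in $s$. The order generated by $G_{K^0}$ in its endomorphism ring is a product of matrix algebras. Hence $\bar s|_{G_{K^0}}$ is semi-simple and the formation of $\End_{G_{K^0}}$ commutes with reduction. Averaging shows that the same is true for $G_K$, so $\bar s$ is irreducible.

If $\bar s$ becomes reducible over $K(\zeta_l)$, then $\bar s\cong\bar s\otimes\chi$ for a character $\chi$ of $\Gal(K(\zeta_l)/K)$ of order $e$, where $1<e\leq \dim s$. On inertia at $v|l$, Fontaine--Laffaille theory writes $\chi$ as a product of powers of fundamental characters with exponents bounded independently of $l$. For large $l$ the relation $\chi^e=1$ forces these exponents to vanish. This is absurd, as $K(\zeta_l)/K$ is totally ramified at $v$.\end{proof}

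The next lemma is the main idea of \cite{PT}, arranged so as not to use regularity.

\begin{lem}\label{sym} For $\lambda$ above a set of primes of positive density, every subrepresentation $s$ of $r_\lambda$ has the following properties.
\begin{enumerate}
\item If $K$ is CM, then $\HT_\tau(s)=w-\HT_{\tau c}(s)$ for all $\tau$.
\item If $K$ has a real place, then $\HT_\tau(s)=w-\HT_\tau(s)$ for some $\tau$.
\end{enumerate}\end{lem}

\begin{proof} Among the places $v\notin S$ which split in $K^0$, choose one for which $Q_v$ has as many distinct roots as possible. For $\lambda$ of another residue characteristic, $r_\lambda(\Frob_v)^{\mathrm{ss}}$ then separates the weights on $r_\lambda$ of a maximal torus of the monodromy group. So a subrepresentation of $r_\lambda|_{G_{K^0}}$ is determined up to isomorphism by its Frobenius polynomial at $v$.

Let $N/\Q$ be a finite Galois extension containing $K$, $M$ and the roots of $Q_v$. Consider the primes $l$ whose Frobenius class in $\Gal(N/\Q)$ is that of complex conjugation, and let $\gamma\in G_{\Q_l}$ lift Frobenius. By purity ${}^\gamma r_\lambda^\vee(-w)\cong r_\lambda$, and the subrepresentation ${}^\gamma s^\vee(-w)$ has the same Frobenius polynomial at $v$ as $s$. The two therefore agree on $G_{K^0}$, and so
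\[ \HT_\tau(s)=w-\HT_{\gamma^{-1}\tau}(s). \]
If $K$ is CM, then $\gamma^{-1}\tau=\tau c$. If $K$ has a real place, then $\gamma$ fixes some $\tau$.\end{proof}

\begin{lem}\label{dec} Suppose that $K$ is CM and that $(\CR,\{\mu_\lambda\})$ is weakly regular, totally odd and polarized. For $\lambda$ as in lemma \ref{sym} we have $r_\lambda\cong r'\oplus h\oplus\mu_\lambda(h^c)^\vee$, where $(s,\mu_\lambda)$ is totally odd and polarized for every irreducible constituent $s$ of $r'$. The representations $h$ and $\mu_\lambda(h^c)^\vee$ have the same Hodge--Tate numbers. So $h$ is regular, and $\dim h$ is at most the number of repeated elements of any $H_\tau$.\end{lem}

\begin{proof} An irreducible $s\subset r_\lambda$ is either non-degenerate or isotropic. In the second case it pairs with another irreducible $s'\cong\mu_\lambda(s^c)^\vee$, and $s\oplus s'$ is non-degenerate. Passing to orthogonal complements gives the decomposition. The character $\mu_\lambda$ has all its Hodge--Tate numbers equal to $w$ (lemma 1.3 of \cite{PT}), so the rest follows from lemma \ref{sym}.\end{proof}

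\begin{lem}\label{two} Suppose that $K$ is totally real. For $\lambda$ above a set of primes of density one, every regular, irreducible, two dimensional constituent $h$ of $r_\lambda$ has totally odd determinant.\end{lem}

\begin{proof} This is an argument of Calegari \cite{Cal}. If $\operatorname{ad}^0h$ is reducible, then $h$ is induced from an algebraic character of a quadratic extension. By regularity this extension has no real place, and the result follows. Otherwise lemma \ref{res} for $\CR\otimes\CR^\vee$ and theorem 4.5.1 of \cite{BLGGT} show that $\operatorname{ad}^0h$ becomes automorphic over a totally real field. By \cite{Ta2} every complex conjugation then has trace $\pm1$ on $\operatorname{ad}^0h$, so is not scalar on $h$.\end{proof}

\section{A criterion for classicality.}\label{sec:crit}

Let $C$ be the completion of $\overline\Q_l$, let $\Sigma$ be a finite set, and let $\fg=\mathfrak{gl}_n(C)^\Sigma$. Write $\mathfrak b\supset\ft$ for the standard Borel and Cartan subalgebras and $W$ for the Weyl group. Let $\rho\in\ft^*=(C^n)^\Sigma$ have all components $(0,-1,\dots,1-n)$. We identify the centre $Z(\fg)$ of $U(\fg)$ with $C[\ft^*]^W$ so that $f$ acts by $f(a)$ on the Verma module of highest weight $a-\rho$. Write $|a|^2$ for the sum of the squares of the coordinates of $a$. If $a$ is integral, let $V_a$ be the irreducible representation with extremal weight $a$.

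Let $t=(t_i)$ and $u=(u_i)$ be two sets of coordinates on $\ft^*$, and set
\[ A=C[[t,u]]/(|u|^2-|t|^2). \]
Let $\mathbb S$ be the $\Z/2$-graded spinor module of the form $|u|^2-|t|^2$. It carries anticommuting odd operators $c_i,c_i'$ with $c_i^2=1$ and $(c_i')^2=-1$. For an $A$-module $N$ the operator $\partial=\sum u_ic_i+\sum t_ic_i'$ on $N\otimes\mathbb S$ has square zero. We write $\Phi(N)$ for its cohomology. Taking total complexes extends $\Phi$ to a cohomological functor on $D^b(A)$. If the form is written as $\sum a_jb_j$ in linear coordinates $a_j,b_j$, then $(\mathbb S,\partial)$ is, up to a shift, the tensor product of the matrix factorizations $(a_j,b_j)$.

Let $\Delta=U(\fg)\otimes_{U(\mathfrak b)}C[[t]]$ be the Verma module of highest weight $t-\rho$. For a bounded complex $Y$ of $\fg$-modules set
\[ \CJ^i(Y)=\varinjlim_j\Ext^i_\fg(\Delta/(t)^j,Y). \]

\begin{lem}\label{soe} Let $\xi$ be a regular integral weight and $L$ the finite dimensional simple module with infinitesimal character $\xi$. Let $Y$ be a bounded complex with $\Ext^*_\fg(L,Y)=0$, on which each $f\in Z(\fg)$ with $f(\xi)\neq0$ is invertible. Put $N^i=\CJ^i(Y\otimes V_{-\xi})$, and let $C[[u]]$ act on $N^i$ so that $f(\xi+u)$ is induced by the action of $f$ on $Y$.

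Then the $N^i$ are $A$-modules. If an endomorphism $T$ of $Y$ is bijective on $N^i$ for all $i\ne d$, then it is bijective on $\Phi(N^d)$.\end{lem}

\begin{proof} We work in the block of $\xi$ in category $\CO$ over $C[[t]]$. The summand $P$ of $\Delta\otimes V_\xi$ in this block is the projective cover of the simple Verma module. We use the following theorems of Soergel (\cite{So}, see also \cite{Fie}).
\begin{itemize}
\item $\End(P)=B:=C[[t]]\otimes_{C[[t]]^W}C[[u]]$, a quotient of $A$.
\item $\mathbb V=\Hom(P,-)$ is fully faithful on projectives.
\item The wall-crossing functor $\theta_\sigma$ of a reflection $\sigma$ satisfies $\mathbb V\theta_\sigma=C[[u]]\otimes_{C[[u]]^\sigma}\mathbb V$.
\end{itemize}
The projective cover of any simple object other than $L$ is a summand of some $\theta_\sigma P'$ with $P'$ projective. We have
\[ \Hom(\theta_\sigma P',P)=\Hom_{C[[t,u]]^\sigma}(\mathbb VP',B). \]
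Choose orthonormal coordinates $u$ in which $\sigma$ changes only the sign of $u_1$. The operator $D=(1-\sigma)/2u_1$ acts on $B$, and so on this module. It commutes with the other coordinates and satisfies $Du_1+u_1D=1$. Hence $Dc_1$ is a contracting homotopy for $\partial$, and $\Hom(\theta_\sigma P',\Phi(P))=0$. Moreover $\Phi(P)$ is killed by $-2t_i=\partial c_i'+c_i'\partial$. So $\Phi(P)$ has finite length and all its constituents are $L$.

Let $I^\bullet$ be a minimal injective resolution of $Y$. It is bounded, and $\Hom_\fg(L,I^i)=\Ext^i_\fg(L,Y)=0$. By the Artin--Rees lemma the functor
\[ E^i(X)=\varinjlim_j\Hom_\fg(X/(t)^j,I^i) \]
is exact on our block, and it kills $L$. Thus $\Phi(E^i(P))=0$ for every $i$, and so $\Phi(E^\bullet(P))=0$. The complex $E^\bullet(P)$ has cohomology $N^i$, because the other blocks of $\Delta\otimes V_\xi$ contribute nothing. Lift $T$ to $I^\bullet$. It is a quasi-isomorphism on the truncations of $E^\bullet(P)$ below and above degree $d$, and the five lemma finishes the proof.\end{proof}

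For the rest of this section and the next, $n=2m$ and $F\subset\overline\Q_l$ is a CM field, Galois over $\Q$, which strictly contains an imaginary quadratic field $F_0$ in which $l$ splits. We take $\Sigma=\Gal(F/F_0)$, and let $S_l$ be the set of places of $F$ induced by these embeddings. Let $G$ be the restriction to $\Q$ of the quasi-split unitary group $U(m,m)$ of $F/F^+$. Then $G(\Q_l)=\prod_{v\in S_l}\GL_n(F_v)$ has Lie algebra $\fg$ over $C$.

Let $X_U$ be the Shimura varieties of $G$ for the CM type $\Sigma$ or its conjugate, and let $d$ be their dimension. Fix a neat tame level $U^l$ and the ring of integers $\CO$ of a large finite extension of $\Q_l$. The spherical Hecke algebra $\T$ of $\GL_n/F$ over $\CO$, away from the bad places, acts on cohomology through base change. We call $x:\T\to\CO$ {\em classical} if it occurs in the coherent cohomology of the canonical extension of an automorphic vector bundle on some $X_{U^lU_l}$.

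Let $\fm\supset\ker x$ be the maximal ideal. We assume that it corresponds to an absolutely irreducible and generic $\bar r:G_F\to\GL_n(\overline{\mathbb F}_l)$. By theorem 1.1 of \cite{CS}, after localizing at $\fm$ the mod $l$ cohomology of $X_U$ vanishes below degree $d$, and the compactly supported cohomology vanishes above degree $d$. The boundary supports only reducible representations. (See the proof of theorem 2.4.2 of \cite{ACC}.) Hence $H^*(X_U,\CO)_\fm$ is free and concentrated in degree $d$. The completed cohomology $\tH=\tH^d(U^l,\CO)_\fm[1/l]$ is therefore a summand of a finite sum of copies of the space of continuous functions on $U_l$.

Let $\fk=(\mathfrak{gl}_m\times\mathfrak{gl}_m)^\Sigma$ be the centralizer of the Hodge cocharacter, with the first block the one on which this cocharacter is non-trivial. Let $\CZ=C[\ft^*]^{W_\fk}\supset Z(\fg)$ be the centre of $U(\fk)$, and let $e\in\CZ$ be the sum of the coordinates in the first blocks.

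An algebraic representation $\kappa$ of $\fk$ defines an equivariant bundle on the flag variety. Pull it back by the Hodge--Tate period map to the toroidal compactification at infinite level, as a module over the sheaf $\CO^\la$ of locally analytic functions. Let $H(\kappa)$ be the cohomology complex of this sheaf. To make $\T$ act on the complex itself we use Godement resolutions, pass to the limit over tame levels and cone decompositions, and take $U^l$-invariants. We need the following results of \cite{RC}. (See theorems 1.1.8--1.1.10 and their proofs, and also section 4 of \cite{BCGP2}.)
\begin{enumerate}
\item[(S1)] $H(1)$ is the complex of locally analytic vectors in completed cohomology, with scalars extended to $C$.
\item[(S2)] The nilpotent radical of the universal parabolic subalgebra kills $\CO^\la$. Hence the action of $Z(\fg)$ on $\CO^\la$ extends to a continuous action of $\CZ$, which is linear over the functions on the flag variety and commutes with $G(\A^\infty)$. The Sen operator on $H^i(H(1))$ is an element $\theta\in\CZ$ of the form $\pm e+\text{constant}$.
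\item[(S3)] The completed structure sheaf has no higher locally analytic vectors. Hence $R\Gamma(\fg,H(\kappa))$ is the limit over $U_l$ of the pro-Kummer-\'etale cohomology of the automorphic bundle of $\kappa$. By the Hodge--Tate spectral sequence it is built from the coherent cohomology of canonical extensions of automorphic bundles.
\end{enumerate}
On $H(\kappa)$ we let $\fg$ act diagonally and $\CZ$ act through $\CO^\la$.

Let $k$ be an integral weight with no repeated entry inside any block. We identify the completion of $\CZ$ at $k$ with $C[[u]]$ by $f\mapsto f(k+u)$.

\begin{thm}\label{crit} Let $N$ be a direct summand of the $C[[t]]\otimes\CZ\otimes\T$-module $\CJ^0(\tH^\la_C\otimes V_{-k})$. Suppose that each element of $N$ is killed by a power of the maximal ideal of $\CZ\otimes\T$ defined by $(k,x)$. Then $N$ is an $A$-module, and if $\Phi(N)\ne0$ then $x$ is classical.\end{thm}

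\begin{proof} Localize all the $H(\kappa)$ at $(k,x)$. This commutes with the functors below and does not change $N$.

Let $\Omega$ be the action of $|\cdot|^2\in Z(\fg)$ on $H(\kappa)$. By (S2) it is given by the diagonal action of the universal Levi subalgebra on $\CO^\la\otimes\kappa$. So Kostant's identity \cite{Ko} in $U(\fk)\otimes\End(\kappa)$ gives
\[ \prod_\nu(\Omega-|\cdot+\nu|^2)=0. \]
Here $\nu$ runs over the weights of $\kappa$, and the coefficients of this polynomial lie in $\CZ$. If $-k$ is not a weight of $\kappa$, then $\Omega$ is invertible on $H(\kappa)$. But it acts on $\CJ^*(H(\kappa))$ as $|t|^2$, which is locally nilpotent. So in that case $\CJ^*(H(\kappa))=0$.

Choose a character $\eta$ of $\fk$ such that $\xi=k+\eta$ is regular. The complex $H(1)\otimes V_{-k}$ is filtered by the $H(\kappa)$ for $\kappa$ a constituent of $V_{-k}|_\fk$. Similarly $H(\eta)\otimes V_{-\xi}$ is filtered by the $H(\kappa)$ for $\kappa$ a constituent of $\eta\otimes V_{-\xi}|_\fk$. In each case just one constituent has $-k$ as a weight, namely the irreducible representation with extremal weight $-k$. Thus
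\[ N^i:=\CJ^i(H(\eta)\otimes V_{-\xi})\cong\CJ^i(H(1)\otimes V_{-k}), \]
compatibly with $t$, $\CZ$ and $\T$. As $f\in Z(\fg)$ acts on $H(\eta)$ by $f(\cdot+\eta)\in\CZ$, the action of $u$ is that of lemma \ref{soe}. It factors through $\End(P)$, and so through $A$.

Completed cohomology is a finite direct sum of its localizations at maximal ideals of $\T$, already as a complex. Choose $T\in\ker x$ outside all of these ideals except $\fm$. By the Poincar\'e lemma $\CJ^i(\tH_C^\la\otimes V_{-k})=0$ for $i>0$. So (S1) shows that $T$ is bijective on $N^i$ for $i\ne d$. It also shows that $N^d$ surjects onto the localization of $\CJ^0(\tH^\la_C\otimes V_{-k})$, with a kernel on which $T$ is bijective.

If $x$ is not classical, then $\Ext^*_\fg(L,H(\eta))=0$ by (S3). By lemma \ref{soe} the operator $T$ is then bijective on $\Phi(N^d)$, and hence on $\Phi(N)$. As it is locally nilpotent there, $\Phi(N)=0$.\end{proof}

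\section{An automorphy lifting theorem.}

\begin{thm}\label{lift} Let $F$, $n$ and $l$ be as in section \ref{sec:crit}. Suppose that $F/F^+$ is unramified at all finite places, that $l>2(n+1)$, and that $\zeta_l\notin F$. Let $(r,\epsilon^{1-n})$ be a totally odd, polarized representation of $G_F$ of dimension $n$ with the following properties.
\begin{enumerate}
\item It is ramified at only finitely many places, all split over $F^+$.
\item For $v|l$ the restriction $r|_{G_{F_v}}$ is crystalline and weakly regular, has trivial reduction, and connects to a sum $\bigoplus_i\chi_{v,i}$ of crystalline characters.
\item $\bar r$ is generic, $\bar r|_{G_{F(\zeta_l)}}$ is irreducible, and $(\bar r,\bar\epsilon^{1-n})$ is ordinarily automorphic.
\end{enumerate}
Then, for some $U^l$, the homomorphism $x:\T\to\CO$ defined by $r$ is classical.\end{thm}

The proof occupies this section. Arrange the Sen weights of $r$ as a weight $k$ with no repeated entry inside a block. Twisting the $\chi_{v,i}$ by unramified characters with trivial reduction, we may assume that no ratio of two of their crystalline Frobenius eigenvalues is $1$ or $\#k(v)$. Put $\chi'_{v,i}=\chi_{v,i}\epsilon^{a_i}$, where the integers $a_i$ are very divisible and decrease rapidly.

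Let $S$ be a finite set of split places of $F^+$ which contains those above $l$, those where $r$ ramifies, and enough others to allow a neat level. Theorem 4.4.1 of \cite{BLGGT} gives a regular algebraic, conjugate self-dual, cuspidal $\pi$ whose Galois representation $r_\pi$ lifts $\bar r$ and is unramified outside $S$. It can be chosen so that $r_\pi$ connects to $\bigoplus_i\chi'_{v,i}$ at $v\in S_l$, and to $r$ at the places of $S$ prime to $l$. By \cite{Mok} it descends to a cohomological representation of $G$, unramified outside $S$. Choose $U^l$ hyperspecial outside $S$ and so small that this descent has invariants.

The groups $H^d(X_U,\CO)_\fm$ share with forms on a definite unitary group the two properties used in patching. First, if $U'$ is normal in $U$, then $H^d(X_{U'},\CO)_\fm$ is projective over $\CO[U/U']$, with invariants $H^d(X_U,\CO)_\fm$. Second, after inverting $l$ they are sums of invariants of discrete automorphic representations with cuspidal base change, so local-global compatibility holds at the split places. We may therefore carry out the construction of section 2 of \cite{CEG} and section 3.2 of \cite{BHS1}. We use the Taylor--Wiles sets $Q_N$ of \cite{Th1}, \cite{Th2}, and patch along an ultrafilter as in section 9 of \cite{Sch}.

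We first enlarge the $Q_N$, which does not affect the vanishing of the dual Selmer group. The group $\bar r(G_{F(\zeta_{l^N})})$ is adequate and independent of $N$. By the appendix to \cite{Th1} its semi-simple elements span the matrix algebra. So we can choose $n^2$ eigenprojectors $\bar e_j$ of such elements which span it. For each $j$ add to $Q_N$ two Taylor--Wiles primes at which the chosen eigenspace of Frobenius has projector $\bar e_j$. We take them of degree one over $\Q$, with residue characteristics distinct from each other and from those of the other places in $S\cup Q_N$.

Patching yields the following objects.
\begin{itemize}
\item A power series ring $S_\infty$ over $\CO$, with augmentation ideal $\fa$, which has among its variables one variable $y_j$ for each Taylor--Wiles prime.
\item An $S_\infty$-algebra $R_\infty$, which is a power series ring over the completed tensor product of the reduced, $l$-torsion free lifting rings at $S$. It has a quotient $R$ such that $R/\fa$ is the universal polarized deformation ring of $\bar r$ unramified outside $S$.
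\item An $R[G(\Q_l)]$-module $M_\infty$, finite projective over $S_\infty[[G(\Z_l)]]$, such that $M_\infty/\fa$ is dual to $\tH^d(U^l,\CO)_\fm$.
\end{itemize}
For an irreducible algebraic representation $\Xi$ of $G$, the patched module $M_\infty(\Xi)$ of weight $\Xi$ and level $G(\Z_l)$ is finite free over $S_\infty[1/l]$. The ring $R_\infty[1/l]$ acts on it through a crystalline quotient, which is reduced and has the same dimension as $S_\infty[1/l]$.

For $\tau\in\Sigma$ choose a lift $\tilde\tau\in G_{F_0}$. Put $r_\tau(\gamma)=r(\tilde\tau^{-1}\gamma\tilde\tau)$ and
\[ \Sh(r)=\bigotimes_{\tau\in\Sigma}\wedge^mr_\tau . \]
The congruence relation (\cite{Wed}; section 5.6 of \cite{DHKZ}) says that Frobenius at a completely split good prime satisfies the Hecke polynomial on $H^d(X_U)$. We choose the CM type, and twist the Galois action by a power of $\epsilon$, so that on homology this polynomial is the characteristic polynomial of $\Sh$ of the universal representation. By the Cebotarev density theorem the corresponding identity holds for every element of $G_F$.

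The abstract group $\Gamma=\prod_NG_F$ acts on $M_\infty$, commuting with $R$ and $G(\Q_l)$. The universal representations of level $Q_N$ patch to $r_\infty:\Gamma\to\GL_n(R)$, and each $\gamma\in\Gamma$ satisfies on $M_\infty$ the characteristic polynomial of $\Sh(r_\infty)(\gamma)$. The diagonal $G_F$ acts in the usual way on $M_\infty/\fa$.

\begin{lem}\label{typic} There is an $R[G(\Q_l)]$-module $M'$ and a $\Gamma\times G(\Q_l)$-equivariant isomorphism $M_\infty\cong\Sh(r_\infty)\otimes_RM'$.\end{lem}

\begin{proof} Consider one of the added primes, with variable $y_j$, and fix $\tau$. A conjugate of a sequence of generators of tame inertia is an element $\gamma\in\Gamma$ with
\[ r_{\infty,\tau}(\gamma)=1+y_je_j,\qquad r_{\infty,\tau'}(\gamma)=1\quad(\tau'\neq\tau), \]
where $e_j$ is an idempotent lifting $\bar e_j$. Let $\mathcal E=\End_R(\Sh(r_\infty))$ and let $\mathcal B\subset\mathcal E$ be the image of $R[\Gamma]$.

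We first show that $R[\Gamma]$ acts on $M_\infty$ through $\mathcal B$, following an argument of Nekov\'a\v r \cite{Nek}. Algebraic functions are dense in the continuous functions on $G(\Z_l)$, so it suffices to treat each $M_\infty(\Xi)$. This module embeds in the product of its fibres $Y$ at the geometric generic points of its support. At such a point $1+y_j$ has infinite order. So the Lie algebra of the Zariski closure of $(r_{\infty,\tau})_\tau(\Gamma)$ contains every $e_j$ in every factor, and this closure is $H=\GL_n^\Sigma$.

Let $H'$ be the closure of $\Gamma$ in $H\times\GL(Y)$. The polynomial identity holds on $H'$. So the kernel $H''$ of $H'\to H$ is unipotent, and $H'=H\ltimes H''$. The weights of $Y|_H$ are among those of $\bigotimes\wedge^m$, which form a single Weyl orbit. Hence $Y|_H$ is a multiple of $\bigotimes\wedge^m$, and the centre of $H$ acts trivially on $\operatorname{Lie}H''$. If $H''\neq1$, it follows that some $v\ne1$ in $H''$ commutes with a maximal torus. For a general $a$ in this torus, $av$ is not semi-simple on $Y$ and yet satisfies a separable polynomial. So $H''=1$, which proves the claim.

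Let $y$ be the product of the $y_j$ over the first $n^2$ added primes, and $y'$ the product over the others. The element $\gamma$ above acts on $\Sh(r_\infty)$ as $\sum_{i=0}^m(1+y_j)^ip_i$, where the $p_i$ are orthogonal idempotents. As $l>m$, the differences of these eigenvalues are $y_j$ times units. Thus $\mathcal B[1/y]$ contains $\sum ip_i$, which is the action of $e_j$ as an element of the $\tau$-th copy of $\mathfrak{gl}_n(R)$. These elements generate $\mathcal E$. So $\mathcal B[1/y]=\mathcal E[1/y]$, and similarly for $y'$.

The sequence $y,y'$ is regular on $M_\infty$, so $M_\infty=M_\infty[1/y]\cap M_\infty[1/y']$. Hence the action of $\mathcal B$ extends to the matrix algebra $\mathcal E$, and the lemma follows by Morita equivalence.\end{proof}

From now on all rigid spaces are over $C$. Write the generic fibre of $R_\infty$ as $\fX^l\times\fX_l$, where $\fX_l$ is the space of lifts at the places of $S_l$. Let $r^l,\pi^l\in\fX^l$ be the points defined by $r$ and $\pi$. Let $\widehat T$ be the space of characters of the diagonal torus of $G(\Q_l)$. The trianguline variety $\Xt\subset\fX_l\times\widehat T$ is the closure of the set of $(y,\delta)$ such that $y$ is trianguline with regular parameter $\delta$. This set is open in $\Xt$ and locally carries a triangulation of the universal family. (See section 2.2 of \cite{BHS1}.)

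Let $\Pi_\infty$ be the Banach dual of $M_\infty$. For an algebraic representation $V$ of the Borel subgroup, let $\CM(V)$ be the coherent sheaf on $\fX^l\times\fX_l\times\widehat T$ dual to the Jacquet module \cite{Em} of $\Pi_\infty^{\mathrm{an}}\otimes V$. We translate $\widehat T$ by the usual fixed character, of weight $\rho$, so that its points are parameters of triangulations. We need four facts. The proofs of the first three use only the properties of $M_\infty$ supplied by the construction above.
\begin{enumerate}
\item[(E1)] $\CM(V)$ is exact in $V$. Its completed stalks are finite free over the completed local rings of the product of $(\operatorname{Spf}S_\infty)^{\mathrm{rig}}$ with weight space. (Section 3.3 of \cite{BHS1} and section 5.2 of \cite{BHS3}; see also \cite{HHS}.)
\item[(E2)] The support $X_l$ of $\CM(1)$ is reduced and is a union of irreducible components of $\fX^l\times\Xt$. (Corollary 3.20 and theorem 3.21 of \cite{BHS1}.)
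\item[(E3)] Let $a$ be an integral weight, $a^+$ its decreasing rearrangement, and $\unr(\varphi)$ an unramified character. If $(p,z^a\unr(\varphi))\in X_l$, then $(p,z^{a^+}\unr(\varphi))\in X_l$. (Section 5.2 of \cite{BHS2}.)
\item[(E4)] If $\varphi_{v,i}/\varphi_{v,j}\notin\{1,\#k(v)\}$ for all $i\ne j$, then a point $(y,z^a\unr(\varphi))$ of $\Xt$ lies on only one irreducible component. (This is in \cite{BHS3} for regular $a$, and is theorem 1.4 of \cite{Wu} in general.)
\end{enumerate}

The {\em refined crystalline space} of weight $a$ consists of the pairs $(y,\varphi)$, where $y\in\fX_l$ is crystalline with Sen weights $a$ and $\varphi$ is an ordering of its Frobenius eigenvalues at each $v$. It is finite flat over the smooth space of crystalline lifts. We call $(y,\varphi)$ {\em general} if three conditions hold: $\varphi$ is as in (E4); the products of the $\varphi_{v,i}$ over distinct sets of indices of the same size are distinct; and the flag defined by $\varphi$ is in general position with respect to the Hodge filtrations.

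Every infinitesimal deformation of $D_{\mathrm{cris}}(y)$ comes from one of $y$, so general points are Zariski dense. A general point is trianguline with parameter $z^{a^+}\unr(\varphi)$. Hence
\[ \jmath(y,\varphi)=(y,z^{a^+}\unr(\varphi)) \]
maps the whole refined crystalline space into $\Xt$.

\begin{lem}\label{comp} There is an irreducible component $\fC$ of the refined crystalline space of weight $k$ which contains a point above $(r|_{G_{F_v}})_{v\in S_l}$ and satisfies $\{r^l\}\times\jmath(\fC)\subset X_l$.\end{lem}

\begin{proof} By lemma 1.3.2 of \cite{BLGGT} the point $\pi^l$ lies on a unique component $\fX'$ of $\fX^l$, and by construction $r^l\in\fX'$. Call a component $Y$ of $\Xt$ automorphic if $\fX'\times Y\subset X_l$. By (E2), a point $p$ of $\Xt$ lies on an automorphic component if and only if $(\pi^l,p)\in X_l$.

The ordinary crystalline lifts form a union of components \cite{Ger}, so $r_\pi$ is ordinary. Its ordinary refinement lies on the same component of the refined crystalline space as that of $\bigoplus\chi'_i$. By the choice of the $a_i$, (E4) applies to the images of both points. The first image lies on an automorphic component, because it is classical. So the unique component through $(\bigoplus\chi_i',\chi')$ is automorphic.

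Let $\psi$ run over the connected component containing $\chi$ and $\chi'$ of the space of tuples of characters with trivial reduction. The points $(\bigoplus\psi_i,\psi)$ form an irreducible subset of $\Xt$. So $(\bigoplus\chi_i,\chi)$ lies on an automorphic component.

Write $\chi=z^a\unr(\varphi)$, so that $a^+=k^+$. By (E3) and (E4) the unique component through $\jmath(\bigoplus\chi_i,\varphi)$ is automorphic. Take $\fC$ to be a component through $(\bigoplus\chi_i,\varphi)$. It surjects onto the crystalline component of $\bigoplus\chi_i$, which contains $(r|_{G_{F_v}})_v$.\end{proof}

On $\fX_l$ let $D_\tau$ be the $\tau$-part of the universal Sen module, with its operator $\Theta_\tau$, and put $D=\bigotimes_\tau\wedge^mD_\tau$. We make $\CZ$ act on $D$ as follows. A symmetric polynomial in the first block at $\tau$ acts on $\wedge^mD_\tau$ by substituting the operators $1\otimes\dots\otimes\Theta_\tau\otimes\dots\otimes1$. A symmetric polynomial in all $n$ coordinates acts by its value on the eigenvalues of $\Theta_\tau$. These polynomials generate $\CZ$. Their relations are respected because they are respected for diagonalizable operators.

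Put $V=V_{-k}$ and $\CN=\CM(V)\otimes D$. This is a coherent sheaf on $\fX^l\times\fX_l\times\widehat T\times(\operatorname{Spec}\CZ)^{\mathrm{an}}$. Let $t$ be the weight of a point of $\widehat T$, and let $k+u$ be the coordinates near $k$ on the last factor.

By (E1), $\CM(V)$ is filtered by sums of copies of the translates $\CM(\nu)$ of $\CM(1)$, where $\nu$ runs over the weights of $V$. By (E2) the characteristic polynomials of the $\Theta_\tau$ on $\CM(\nu)$ have roots $t-\nu$. So for different $\nu$ the supports have no common component. As all these sheaves are torsion free over weight space, an endomorphism of $\CM(V)$ or of $\CN$ which vanishes on the graded pieces is zero. This has two consequences.

First, the action of $Z(\fg)$ on $\CM(V)$ through $\Pi_\infty^{\mathrm{an}}$ is given by the functions through which it acts on $D$. Indeed both actions of $f$ are $f(t-\nu)$ on $\CM(\nu)$.

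Second, $|u|^2=|t|^2$ on $\CN$ near the locus $t=u=0$. Indeed only $\nu\in-Wk$ contribute there, and on the corresponding piece $f(k+u)=f(t-\nu)$ for all $f\in Z(\fg)$. The function $|u|^2$ is invariant under the stabilizer of $k$, so it is a power series in the $f(k+u)-f(k)$, and the equality follows.

\begin{lem}\label{nonzero} For every $(y,\varphi)\in\fC$ the completed stalk $\widehat\CN$ of $\CN$ at $(r^l,y,\unr(\varphi),k)$ satisfies $\Phi(\widehat\CN)\ne0$.\end{lem}

\begin{proof} The cohomology sheaves of $(\CN\otimes\mathbb S,\partial)$ are coherent, so the assertion is Zariski closed on $\fC$. We may therefore assume that $(y,\varphi)$ is general.

Suppose that $(y,\delta)\in\Xt$, where $\delta=z^a\unr(\varphi)$ and $a\in Wk$. By semicontinuity \cite{KPX} there is, for each $i$, a non-zero map to $\wedge^iD_{\mathrm{rig}}(y)$ from the rank one $(\varphi,\Gamma)$-module of $\delta_1\cdots\delta_i$. As $(y,\varphi)$ is general, the saturation of its image has weight $k_1^++\dots+k_i^+$. Submodules have larger weights, so $a_1+\dots+a_i\geq k_1^++\dots+k_i^+$ at every $\tau$. Thus $a=k^+$.

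It follows that the completed stalk $M$ of $\CM(V)$ is that of $\CM(1)$ at $(r^l,\jmath(y,\varphi))$. It is non-zero by lemma \ref{comp}. Near this point the triangulation extends over $\Xt$. So, after permuting the coordinates $t$, the $\Theta_\tau$ are triangular with eigenvalues $k+t$. At the point itself they are semi-simple, because $y$ is crystalline.

Decompose $D_\tau$ according to the eigenvalues at $y$. The summands have rank one or two, and the completion of $D$ at $k$ is the tensor product of those indexed by the first blocks of $k$. If $k_i$ is not repeated, then $u_i=t_i$. If $k_i=k_j$ is repeated, then on the corresponding factor of rank two
\[ u_i+u_j=t_i+t_j,\qquad u_i-u_j=\begin{pmatrix}h&b\\0&-h\end{pmatrix}, \]
where $h=\pm(t_i-t_j)$ and $b$ vanishes at our point.

Write $|u|^2-|t|^2$ as the corresponding sum of differences of squares. Up to constants, the factorizations attached to these terms are $(0,2t_i)$, $(0,2(t_i+t_j))$ and
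\[ \left(\begin{pmatrix}0&b\\0&-2h\end{pmatrix},\begin{pmatrix}2h&b\\0&0\end{pmatrix}\right). \]
These are the Koszul complexes on $t_i$, on $t_i+t_j$ and on $(h,b)$, with their degrees reduced modulo two. So $\Phi(\widehat\CN)$ is the total Koszul homology of $M$ with respect to a sequence in the maximal ideal. It is non-zero by Nakayama's lemma.\end{proof}

\begin{proof}[Proof of theorem \ref{lift}] Apply lemma \ref{nonzero} at a point $(y,\varphi)$ above $r$. By (E1) and Nakayama's lemma, $\Phi(\widehat\CN/\fa)\ne0$.

Let $N$ be the quotient by $\fa$ of the completed stalk of $\CM(V)$. It is finite free over $C[[t]]$. It is dual to the generalized $(x,\unr(\varphi))$-eigenspace $N^\vee$ in the Jacquet module of $\tH^\la_C\otimes V$. By lemma \ref{typic} we have $N=D\otimes N'$, where the Galois group at $l$ acts through the first factor. So $\CZ$ acts on $N$ in two ways: through $D$, and by (S2). We claim that these agree.

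They agree on $Z(\fg)$, as we saw above. By (S2), $\theta$ acts in the second way as $-e+c$ acts in the first, where $c$ is a constant. On a non-zero graded piece of $N$ the eigenvalues of these operators are values of $\theta$, respectively of $-e+c$, on the orbit $W(t-\nu)$. As the $t_i$ are independent variables, this forces $\theta=-e+c$. So the actions agree on $Z(\fg)[e]$.

The stabilizer of $e$ in $W$ is $W_\fk$. Hence $f\CZ\subset Z(\fg)[e]$ for some non-zero $f\in Z(\fg)$. This $f$ acts by $f(t-\nu)$ on the graded pieces, so is injective on $N$. The claim follows.

Thus $\widehat\CN/\fa$, the part at $k$ of $N\otimes D$, is a direct sum of copies of the part $N_k$ of $N$ for the action (S2). Hence $\Phi(N_k)\neq0$, and by duality $\Phi(N_k^\vee)\ne0$.

Finally, $N^\vee$ is a direct summand of $\CJ^0(\tH_C^\la\otimes V)$. To project onto it, average over compact open subgroups of the unipotent radical and of the torus, and then take the Riesz projector of a compact Hecke operator at $l$ (section 4.2 of \cite{Em}). On the $(t)^j$-torsion the result is finite dimensional, and one takes the required generalized eigenspace. These projections commute with $t$, $\CZ$ and $\T$. So theorem \ref{crit} applies to $N_k^\vee$.\end{proof}

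\section{Applications.}

Let $F$ be a CM field and let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$ whose infinitesimal characters are integral and have no entry more than twice. Write $\As$ for tensor induction along a quadratic extension, and $\delta$ for the quadratic character of that extension.

Suppose that $F$ is imaginary and that $\nu$ is a totally even algebraic character of $G_{F^+}$. We call $\Pi$ {\em odd with multiplier $\nu$} if $\Pi^c\cong\Pi^\vee\otimes\nu$ and the partial $L$-function $L(z,\As\Pi\otimes\nu^{-1})$ has a pole at $z=1$. A representation of $G_F$ which corresponds to such a $\Pi$ will be called {\em $\nu$-automorphic}. On the Galois side, if $(s,\mu)$ is totally odd and polarized, then $\As s$ contains the totally even member $\mu^+$ of $\{\mu,\mu\delta\}$.

If $F$ is totally real, we call $\Pi$ odd if its base change to some totally imaginary quadratic extension is cuspidal and odd. The same then holds for every such extension over which it stays cuspidal, because $\As$ of a base change is $\Sym^2\oplus(\wedge^2\otimes\delta)$.

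By section 9 of \cite{FP}, an odd $\Pi$ has an $l$-adic representation, which matches it at the places prime to $l$ where $\Pi$ is unramified. We will use cyclic base change and automorphic induction \cite{AC} freely. If $L/E^+$ is biquadratic with group $\langle c,\sigma\rangle$ and $E=L^\sigma$, then
\begin{equation}\label{as} \As_{E/E^+}\Ind_L^Es=\Ind\As_{L/L^c}s\ \oplus\ \Ind\As_{L/L^{c\sigma}}s. \end{equation}
The Asai $L$-function of an automorphic induction factors in the same way.

\begin{lem}\label{bc} If $r$ is as in theorem \ref{lift} and is pure, then it is $(\epsilon^{1-n})^+$-automorphic.\end{lem}

\begin{proof} Coherent cohomology is computed by automorphic forms \cite{Su}. So $x$ occurs in an automorphic representation of $G$ whose infinitesimal character is algebraic and is regular for $\fk$. This is a constituent of the induction of a cuspidal representation $\pi_0\otimes\pi_1\otimes\dots\otimes\pi_j$ of a Levi subgroup, where $\pi_0$ lives on a unitary group in an even number of variables.

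By purity all the normalized Satake parameters have absolute value one. So the parameter \cite{Mok} of $\pi_0$ is a sum of conjugate symplectic cuspidal representations. After twisting by $|\det|^{(1-n)/2}$ these are odd with the stated multiplier, and so have Galois representations. For $i>0$, Clozel's purity lemma (lemma 4.9 of \cite{Cl}) shows that $\pi_i$ and $\pi_i^{c\vee}$ have the same infinitesimal character. So $\pi_i$ is regular, and its twist has a Galois representation by \cite{HLTT}. As $r$ is irreducible, $j=0$ and the parameter of $\pi_0$ has one term.\end{proof}

\begin{lem}\label{desc} Let $F'/F$ be a soluble Galois extension of CM fields, with $F'$ containing an imaginary quadratic field. Let $s$ be a representation of $G_F$ such that $s|_{G_{F'}}$ is irreducible and $\nu$-automorphic, with $\nu|_{G_{F'}}$ invariant under $\Gal(F'/F)$. Then $s$ corresponds to an odd cuspidal representation.\end{lem}

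\begin{proof} We descend by cyclic steps $F_2/F_1$ of prime degree, with $F_1$ imaginary except perhaps at the last step. Suppose that $s|_{G_{F_2}}$ corresponds to $\Pi_2$, which is odd with a multiplier $\nu_2$ extending $\nu$. Then $\Pi_2$ is invariant, and so descends to some $\Pi_1$. If $F_1$ is totally real, then $\Pi_1$ is odd by definition.

Otherwise let $\sigma$ generate $\Gal(F_2/F_1)$. The character $\nu_2^\sigma/\nu_2$ is trivial on $G_{F'}$ and twists $s|_{G_{F_2}}$ to itself. As $s|_{G_{F'}}$ is irreducible, it is trivial on $G_{F_2}$, and being even it is trivial. So $L(z,\As\Pi_2\otimes\nu_2^{-1})$ is the product of the $L(z,\As\Pi_1\otimes\nu_1^{-1})$ over the extensions $\nu_1$ of $\nu_2$. One factor has a pole at $z=1$, so again $\Pi_1$ is odd.

In either case the Galois representation of $\Pi_1$ agrees with $s$ on $G_{F_2}$. Hence a twist of $\Pi_1$ by a character of $\Gal(F_2/F_1)$ corresponds to $s|_{G_{F_1}}$.\end{proof}

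\begin{thm}\label{const} Let $F$ be a CM field, Galois over $\Q$, and let $\CR$ be a pure, weakly regular, weakly compatible system of representations of $G_F$. For $\lambda$ above a set of primes of density one there is a CM field $F'\supset F$, Galois over $\Q$ and containing an imaginary quadratic field, with the following property. If $s$ is an irreducible constituent of $r_\lambda$ and $(s,\mu)$ is totally odd and polarized, then $s|_{G_{F'}}$ is irreducible and $\mu^+$-automorphic.\end{thm}

\begin{proof} Adjoining a suitable imaginary quadratic field, we may assume that $F$ is imaginary. To reach even dimension we use Harris's device of tensoring with an induced character. Let $L$ be the compositum of $F$ with a real quadratic field not contained in $F^0$, and let $\sigma$ generate $\Gal(L/F)$. Choose an algebraic character $\chi=\phi/\phi^c$ of $G_L$ whose Hodge--Tate numbers at $\tau$ and $\tau\sigma$ are far apart for all $\tau$. Then $\CR\otimes\Ind_L^F\chi$ is pure and weakly regular.

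Take $\lambda|l$ as in lemma \ref{res} for this system, with $l$ large. For each of the finitely many pairs $(s,\mu)$, the representation $s'=\Ind_L^F(s\chi)$ is irreducible, totally odd and polarized, and has even dimension $n$. By lemma A.2.5 of \cite{BLGGT} it has an algebraic twist with multiplier $\epsilon^{1-n}$.

By proposition 3.3.1 of \cite{BLGGT} the reductions of these twists become ordinarily automorphic over a CM field, Galois over $\Q$, which may be taken linearly disjoint from any given finite extension of $F$. Adjoin to it an imaginary quadratic field in which $l$ splits, and a soluble, totally real Galois extension of $\Q$ with large completions at the finitely many relevant primes. With all these choices suitably disjoint, we obtain a field $E$ over which theorem \ref{lift} applies. By lemma \ref{bc} each $s'|_{G_E}$ is $\mu^+$-automorphic.

Put $F'=EL$. The automorphic representation of $s'|_{G_E}$ is induced from a cuspidal $\pi$ over $F'$, and one of the two factors in (\ref{as}) has a pole. If it is the first, then $\pi$ is odd. If it is the second, then $\pi^{c\sigma}\cong\pi^\vee\otimes\mu$. In that case Clozel's purity lemma shows that $\pi$ and $\pi^\sigma$ have the same infinitesimal character, so $\pi$ is regular.

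Either way $\pi$ has a Galois representation, by \cite{FP} or \cite{HLTT}. Replacing $\pi$ by $\pi^\sigma$ if need be, it is $s\chi$. As $(s\chi)^{c\sigma}\not\cong(s\chi)^c\cong(s\chi)^\vee\mu$, the second case does not occur. Finally, $\As\chi$ is trivial, so $\pi\otimes\chi^{-1}$ is odd with multiplier $\mu^+$.\end{proof}

We will use Brauer's theorem in the following form. If $K'/K$ is finite Galois and $r$ is a semi-simple representation of $G_K$, then
\begin{equation}\label{brauer} r=\sum_in_i\Ind_{K_i}^Ks_i\qquad(n_i\in\Z), \end{equation}
where each $K'/K_i$ is nilpotent and each $s_i|_{G_{K'}}$ is an irreducible constituent of $r|_{G_{K'}}$. Indeed Brauer's theorem reduces us to the case that $K'/K$ is nilpotent. That case is Clifford theory (see theorem 6.22 of \cite{Is}), and there one may take all $n_i>0$.

\begin{thm}\label{cm} Theorem \ref{B} holds, and so does theorem \ref{A} in case (2b).\end{thm}

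\begin{proof} Apply lemma \ref{dec} and theorem \ref{const} to $\CR|_{G_{\tF}}$. This gives the first assertion of theorem \ref{B}. Under the further hypotheses we can choose $\lambda$ so that $\dim h\le1$, or so that $F$ is totally real, $\dim h\le2$ and lemma \ref{two} applies.

Each irreducible constituent $s$ of $r_\lambda|_{G_{F'}}$ is then a character, or is $\mu_\lambda^+$-automorphic, or is $(\det s)^+$-automorphic. In the last two cases the multiplier is invariant under the stabilizer of $s$ in $\Gal(F'/F)$. So by class field theory and lemma \ref{desc}, every $s_i$ in (\ref{brauer}) for $F'/F$ corresponds to a cuspidal representation. This proves the assertion about $L$-functions. The system is automorphic over $F'$. If $F$ is totally real, then (\ref{brauer}) for $F'/(F')^+$ shows that it is automorphic over $(F')^+$.\end{proof}

To pass to quadratic extensions we need one more lemma. Its proof adapts the twisting argument of \cite{Ta1}.

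\begin{lem}\label{unind} Let $K$ be a quadratic extension of a totally real field $F$, and let $s$ be a representation of $G_K$. If $\Ind_K^Fs$ is irreducible and corresponds to an odd cuspidal representation, then $s$ corresponds to a cuspidal representation.\end{lem}

\begin{proof} Let $\sigma$ generate $\Gal(K/F)$. The given representation is induced from a cuspidal $\pi$ over $K$. Regard the Satake parameters $\pi_v$ and the Frobenius eigenvalues $s_v$ as elements of $\Z[\C^\times]$. For almost all $v$ we have
\begin{equation}\label{sum} \pi_v+\pi_{\sigma v}=s_v+s_{\sigma v}. \end{equation}
This settles the inert places. Let $v_1,v_2$ be places split over $F$, with large and distinct residue characteristics. It suffices to show that either $\pi_{v_i}=s_{v_i}$ for both $i$, or $\pi_{v_i}=s_{\sigma v_i}$ for both $i$. For then one of $\pi$ and $\pi^\sigma$ matches $s$ almost everywhere.

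Choose an imaginary quadratic field $F_0$, split at both residue characteristics, such that irreducibility and cuspidality persist over $E=FF_0$. Put $L=KF_0$, and choose places $\tilde v_i|v_i$ of $L$. One of the factors in (\ref{as}) for $\pi_L$ has a pole, say that of $c'\in\{c,c\sigma\}$. Fix a prime $p>2\dim s$ and a primitive $p$-th root of unity $\zeta$. By the Grunwald--Wang theorem there is a character $\phi:G_L\to\mu_p$ with the following properties.
\begin{itemize}
\item It is unramified above the residue characteristics of the $v_i$. It takes the value $\zeta$ at $\Frob_{\tilde v_i}$, and the value $1$ at the other three places above $v_i|_F$.
\item It is ramified at exactly one of the four places above an auxiliary good place of $F$ which splits completely in $L$.
\end{itemize}
Put $\psi=\phi/\phi^{c'}$. Twisting by $\psi$ does not change the factor with the pole. So the induction of $\pi_L\otimes\psi$ to $E$ is cuspidal and odd, and has a Galois representation $R$.

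Inertia at the auxiliary places shows that $(\psi,\psi^\sigma)$ maps the kernel $H$ of $(s\oplus s^\sigma)|_{G_L}$ onto $\mu_p^2$. So $s$ and $s^\sigma$ remain irreducible and distinct on $\ker(\psi,\psi^\sigma)$, and there $R$ agrees with $s\oplus s^\sigma$. Hence $R|_{G_L}\cong s\alpha\oplus s^\sigma\alpha^\sigma$ for a character $\alpha$ of $\mu_p^2$. Approximating $g\in H$ by Frobenius elements, we see that the eigenvalues of $R(g)$ are $\psi(g)$ and $\psi^\sigma(g)$. A group is not the union of two proper subgroups, so $\alpha=\psi$ or $\alpha=\psi^\sigma$.

In the first case $[\zeta]\pi_{v_i}+\pi_{\sigma v_i}=[\zeta]s_{v_i}+s_{\sigma v_i}$. By (\ref{sum}) the element $\pi_{v_i}-s_{v_i}$ is invariant under $[\zeta]$. Its support has fewer than $p$ elements, so it is zero. The second case gives $\pi_{v_i}=s_{\sigma v_i}$ in the same way.\end{proof}

\begin{thm}\label{quad} Theorem \ref{A} holds in case (2a).\end{thm}

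\begin{proof} If $K$ is totally real, this is contained in theorem \ref{cm}. Otherwise $K$ lies in no CM field, and $\widetilde K=K\tF$ is a quadratic extension of $\tF$ with a real place. For $\lambda$ as in lemma \ref{sym}, an irreducible constituent $s$ of $r_\lambda|_{G_{\widetilde K}}$ has the same $\tau$-Hodge--Tate numbers as $s^\vee\mu_\lambda$ for some $\tau$, where $\mu_\lambda$ is the multiplier. By regularity $s$ is non-degenerate for the given pairing.

Fix a prime $q$ which splits completely in $\widetilde K$ and lies below no place of $S$. Choose a quadratic character $\chi$ of $G_K$ which is ramified at exactly one place above $q$. The system $\Ind_K^F(\CR\otimes\chi)$ is pure and weakly regular. For $\lambda\nmid q$ its irreducible constituents over $\tF$ are the $\Ind_{\widetilde K}^{\tF}(s\chi)$. They are totally odd and polarized, with multiplier $\mu_\lambda$.

Let $F'$ be the maximal totally real subfield of the field given by theorem \ref{const}. Write $r_\lambda$ as in (\ref{brauer}) for $KF'/K$. Then $K_i=KF_i$, where $F\subset F_i\subset F'$. By lemma \ref{desc} each $\Ind_{K_i}^{F_i}(s_i\chi)$ corresponds to an odd cuspidal representation. So by lemma \ref{unind} each $s_i$ corresponds to a cuspidal representation. The same argument with $F_i=F'$ shows that $\CR$ is automorphic over $KF'$.\end{proof}

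\begin{cor}\label{st} Let $K$ be a quadratic extension of a totally real field and let $E/K$ be an elliptic curve without complex multiplication. Then $E$ satisfies the Sato--Tate conjecture.\end{cor}

\begin{proof} If $K$ has no real place, then it is CM and this is proved in \cite{ACC}. Otherwise theorem \ref{quad} applies to $\Sym^jH^1(E)$, with multiplier $\epsilon^{-j}$, for each $j\geq1$. By Serre's open image theorem all the $s_i$ have dimension $j+1>1$. The $L$-function of a unitary cuspidal representation of $\GL_{j+1}$ is holomorphic and non-zero for $\operatorname{Re}z\geq1$. So the same holds for the normalized partial $L$-function of $\Sym^jH^1(E)$, and Serre's equidistribution criterion applies.\end{proof}

\begin{cor}\label{pic} Let $X$ be a smooth Picard curve over a totally real field $F$. Then $L(H^1(X),z)$ continues meromorphically to $\C$.\end{cor}

\begin{proof} An eigenspace for $y\mapsto\zeta_3y$ on $H^1(X)$ is a pure weakly compatible system $\CR$ of rank three over $F(\zeta_3)$, whose induction to $F$ is $H^1(X)$. Its Hodge--Tate numbers are $0,0,1$ or $0,1,1$. Complex conjugation acts by $-1$ on $H^2(X)$, so the pairing $(a,b)\mapsto a\cup cb$ on $\CR$ is symmetric. Thus $\CR$ is totally odd and polarized, and theorem \ref{B} applies.\end{proof}

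\end{document}
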